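\documentclass[11pt]{amsproc}

\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\DeclareMathOperator{\GI}{GI}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\title[Almost all words are surjective in large rank]{Almost all words are surjective on finite simple groups of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conjecture of Shalev predicts that a word which is not a proper power is surjective on every finite simple group of sufficiently large rank. We prove this for almost all words, namely for every word outside the commutator subgroup which satisfies the small cancellation condition $C'(1/100)$. For small cancellation words inside the commutator subgroup we obtain surjectivity on all large alternating groups, and on all classical groups of large rank over any fixed finite field.
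\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The subject of this article is the equation $w(x_1,\ldots,x_d)=g$ in finite simple groups of large rank, or equivalently in their algebraic ultraproducts. Schneider and Thom \cite{ST1} determined the normal subgroups of such an ultraproduct. There is a largest proper one, $N^{\rm pr}$, given by the sequences whose normalized projective rank length (or Hamming length) tends to zero. In \cite{ST2} they showed that every non-trivial word is surjective on the quotient by $N^{\rm pr}$. This solves the equation up to an error of small rank. We shall solve it exactly, for every $g$ and for almost every $w$.

Let $F$ be the free group on $x_1,\ldots,x_d$. For $w\in F$ and a group $H$ we write $w(H)$ for the set of values of $w$ on $H^d$. The conjecture of Shalev is that, if $w$ is not a proper power, then $w(H)=H$ for all finite simple groups $H$ of sufficiently large rank, alternating groups included; see \cite[Conjecture~4.6]{Lie} and the introduction of \cite{ST2}. It was first stated for all large simple groups \cite[Conjecture~8.3]{BGG}, but that form fails for $\PSL_2(q)$ by \cite{JLO}. The analogue for infinite symmetric groups is true, see \cite{DM}.

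Word images are known to be large \cite{Lar,LS}. Surjectivity has been proved for words of special shape, notably for the commutator \cite{LOST1} and for products of two words in disjoint variables \cite{LST,GLOST}. It is also obvious when the exponent sums of $w$ are coprime, since one can then substitute powers of $g$. Beyond this case even the smallest conjugacy classes cause trouble.

\begin{example}
Suppose that all exponent sums of $w$ are divisible by $6$. Substituting powers of one element then yields only sixth powers. However, a $3$-cycle is not a cube in $A_n$, and a transvection is not a square in $\Sp_{2m}(2)$. Indeed, a square root of the latter would have exactly one Jordan block of size three, while unipotent blocks of odd size occur in pairs. In the ultraproduct these elements lie in the minimal normal subgroup, so no statement about the quotient by $N^{\rm pr}$ can detect them.
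\end{example}

Let $w=y_1\cdots y_\ell\neq1$ be cyclically reduced. We say that $w$ satisfies $C'(1/100)$ if no two of the $2\ell$ cyclic shifts of $w$ and $w^{-1}$ have a common prefix of length at least $\ell/100$. Shifts are counted with multiplicity, so proper powers are excluded. By a \emph{classical group of dimension $n$ over $\FF_q$} we mean one of the quasisimple groups $\SL_n(q)$, $\SU_n(q)$, $\Sp_n(q)$, $\Omega_n(q)$ ($nq$ odd) and $\Omega^\pm_n(q)$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $w\in F$ be a cyclically reduced word satisfying $C'(1/100)$.
\begin{enumerate}[(i)]
\item There is $n_0(w)$ such that $w(A_n)=A_n$ for all $n\geq n_0(w)$.
\item If $w\notin[F,F]$, there is $n_0(w)$ such that $w(H)=H$ for every classical group $H$ of dimension $n\geq n_0(w)$ over any finite field.
\item If $w\in[F,F]$, then for every $q$ there is $n_0(w,q)$ such that $w(H)=H$ for every classical group $H$ of dimension $n\geq n_0(w,q)$ over $\FF_q$.
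\end{enumerate}
\end{theorem}

For $d\geq2$, the proportion of cyclically reduced words of length $\ell$ which satisfy $C'(1/100)$ tends to one \cite{AO}, and the proportion lying in $[F,F]$ tends to zero \cite{Sha}. Every finite simple group of large rank is alternating or a quotient of a classical group. Hence we obtain:

\begin{corollary}
Shalev's conjecture holds for almost all words: for $d\geq2$, the proportion of cyclically reduced words of length $\ell$ which are surjective on all finite simple groups of sufficiently large rank tends to one as $\ell\to\infty$. These words are surjective on every algebraic ultraproduct of finite simple groups whose rank tends to infinity.
\end{corollary}

We do not settle the conjecture for all non-power words, and we do not know whether the bound in (iii) can be made independent of $q$.

The main tool is a finite partial action of $F$, which we call a \emph{port}. Wherever a representation of $F$ contains parallel copies of a port, the value of $w$ can be multiplied by an arbitrary commutator, with no other effect up to conjugacy. We use ports to turn highly structured solutions into solutions for arbitrary $g$. Several ideas are borrowed. Solving word equations by cochains with values in monomial matrices goes back to \cite{ET,ST2}. Ports are assembled from tracks like the walls of \cite{Wis}, and embedded by the method of \cite{AO}. Joining permutation representations by exchanging edges is familiar from \cite{Con}, and Lemma~\ref{lem:tower} is a linear analogue of Rokhlin's lemma. The deep inputs are the Ore conjecture and the virtual specialness of small cancellation groups.

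Groups act on the right. For classical groups we follow the notation of \cite{Wil}.

\section{Auxiliary geometric results}\label{sec:geo}

To treat all families together, we use the word \emph{space} for one of the following:
\begin{enumerate}[(i)]
\item a finite set;
\item a finite-dimensional vector space over $\FF_q$ (the \emph{linear case});
\item such a vector space with a non-degenerate alternating form $f$, or with a quadratic form $Q$ whose polar form $f$ is non-degenerate, or a finite-dimensional vector space over $\FF_{q^2}$ with a non-degenerate hermitian form $f$.
\end{enumerate}
Within one argument, the kind of space and $q$ are fixed. We write $\GI(V)$ for the group of all automorphisms of $V$, which we call isometries. The notation $V=V_1\perp\cdots\perp V_r$ stands for a partition, a direct sum, or an orthogonal direct sum, respectively. The $V_i$ are called \emph{summands}, and the \emph{complement} of $V_i$ is the sum of the others. The dimension of a set is its cardinality. A \emph{plane} is a space of dimension two, which in case (iii) is required to be hyperbolic.

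For $g\in\GI(V)$ let $\mu(g)$ be the largest dimension of an eigenspace of $g$ over $\overline{\FF}_q$. For sets, let $\mu(g)$ be the number of cycles. We need three known facts.

\begin{enumerate}[(F1)]
\item Let $\dim V\geq50$. Then $H=\GI(V)'$ is the corresponding alternating or classical group, and each of its elements is a commutator \cite{Ore,LOST1,LOST2}. The quotient $\GI(V)/H$ is detected by sign, determinant, spinor norm and Dickson invariant. Hence $\GI(Z)\cap H=\GI(Z)'$ for a summand $Z$ of dimension at least $50$, and $\GI(W)H=\GI(V)$ for a summand $W$ which has a plane as a summand.
\item Every space of dimension at least three has a plane as a summand. A space $W$ is isometric to a summand of any sum of at least $\dim W$ planes, and hence of any space of dimension at least $2\dim W+2$.
\item Call a pair $(V,g)$ \emph{indecomposable} if $V$ is not the sum of two non-zero invariant summands. Then $\mu(g)\leq2$, since in cases (ii) and (iii) the $\langle g\rangle$-module $V$ is indecomposable or the sum of an indecomposable module and its dual. Up to isometry, the number of indecomposable pairs of dimension at most $D$ having a given eigenvalue is bounded by a number $\nu(D)\geq D$ independent of $q$; see \cite{Wal}.
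\end{enumerate}

A \emph{tower} for $g$ with \emph{base} $U$ and \emph{height} $h$ is a sequence of summands $U,Ug,\ldots,Ug^{h-1}$ of one decomposition, its \emph{levels}, such that $g$ maps the complement of each level but the last onto the complement of the next. This last condition is automatic outside the linear case.

\begin{lemma}\label{lem:tower}
For each $h\geq2$ there is $\varepsilon>0$ such that the following holds. If $V\neq0$ and $\mu(g)\leq\varepsilon\dim V$, then $V$ is the sum of a tower of height $h$ and a summand $R$, where $R$ has a plane as a summand and is isometric to a summand of the base.
\end{lemma}

\begin{proof}
Put $n=\dim V$, $\mu=\mu(g)$ and $\delta=1/(21h^2)$. Choose $\varepsilon\leq\delta$ with $\delta\log(\delta/\varepsilon)\geq60$. Note that $\delta n\geq\mu\geq1$, and put $t=\lceil\delta n\rceil$. We claim that $V$ is the sum of a summand of dimension at most $\delta n$ and of at most $t$ towers, whose bases are points, lines or planes in cases (i), (ii), (iii), respectively.

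The claim implies the lemma. Cut the towers into pieces of height $h$, and put the left-over levels and one full piece into $R$. Then $\dim R\leq\delta n+2h(t+1)\leq7h\delta n=n/(3h)$. The other pieces form one tower whose base has dimension at least $2n/(3h)$, and (F2) applies.

For sets, the cycles of $g$ prove the claim. Consider case (iii), and let $\FF$ be the field of scalars. Suppose that $m$ towers have been constructed, and let $R$ now be their complement. We find a further tower in $R$ of height
\[
s=\left\lfloor\frac{\dim R}{20(m+\mu)}\right\rfloor ,
\]
where we may assume $s\geq1$. For $u\in R$, the vector $ug$ is orthogonal to all levels except possibly the $m$ bases. So $R\cap Rg^{-1}$ has codimension at most $2m$ in $R$, and $R_0=\bigcap_{|i|<s}Rg^i$ has codimension at most $4ms$ in $R$. We look for $u,v\in R_0$ with
\begin{align*}
f(ug^i,v)&=\delta_{i0}&&(|i|<s),\\
f(ug^i,u)=f(vg^i,v)&=0&&(0<i<s),\\
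Q(u)=Q(v)&=0.
\end{align*}
Here $Q(u)=f(u,u)$ in the hermitian case, and the last line is omitted in the alternating case. Then $\langle u,v\rangle$ is the base of the desired tower.

These equations prescribe the values of $e\leq8s$ quadratic forms on the $\FF_q$-space $R_0\times R_0$. Take a non-trivial linear combination of these forms. Its polar form, restricted to a suitable pair of the factors $R_0$, is $(u,u')\mapsto\Tr_{\FF/\FF_q}f(uP(g),u')$, where $P\neq0$ is a Laurent polynomial with exponents in $(-s,s)$. Factoring $P$ shows $\dim\ker P(g)\leq2s\mu$. Moreover, $R_0P(g)\subseteq R$ and $R$ is non-degenerate. So the polar form has rank at least
\[
\dim R-8ms-2s\mu>16s\geq2e.
\]
The average of a non-trivial additive character of $\FF_q$ over the values of a quadratic form of polar rank $\kappa$ has absolute value at most $q^{-\kappa/2}$. Here this is less than $q^{-e}$. By Fourier inversion on $\FF_q^e$, the system has a solution.

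In the linear case the argument is the same, with $f$ the pairing between $V$ and its dual, and with only the first line of equations. Now $v$ is taken from the annihilator of the earlier towers, which is dual to $R$, cut down in the same way as $R_0$. The new levels are the lines $\langle ug^i\rangle$, with complements $\ker(vg^i)$.

If the complement still had dimension greater than $\delta n$ after $t$ steps, the heights would add up to at least
\[
\sum_{m<t}\left(\frac{\delta n}{20(m+\mu)}-1\right)\geq\frac{\delta n}{20}\log\frac{t}{\mu}-t\geq3n-t>n.
\]
This is impossible, so the claim follows.
\end{proof}

The next lemma splits an arbitrary isometry into a repeated part, a tower, and a small remainder.

\begin{lemma}\label{lem:dec}
For each $h\geq2$ there is $D$ such that, for each $N\geq3$, the following holds whenever $\dim V$ is large in terms of $h$ and $N$. For every $g\in\GI(V)$ there is a decomposition
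\[
V=(U_1\perp\cdots\perp U_N)\perp(U'\perp U'g\perp\cdots\perp U'g^{h-1})\perp W\perp W'
\]
such that:
\begin{enumerate}[(i)]
\item the $U_i$ and their complements are invariant, and the pairs $(U_i,g)$ are all isometric to one pair $(U,T)$, which is a sum of pairs of dimension at most $D$;
\item the second bracket is a tower;
\item $W$ is isometric to a summand of $U$, and $W'$ to a summand of $U'$;
\item either $W$ has a plane as a summand, or $U=W=0$ and $\dim U'\geq50$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\varepsilon$ from Lemma~\ref{lem:tower} and put $D=\lceil4/\varepsilon\rceil$. Decompose $(V,g)$ into indecomposable pairs. From those of dimension at most $D$, remove batches of $N$ mutually isometric ones for as long as possible. The batches form $U_1\perp\cdots\perp U_N$. For the sum $V_0$ of the remaining pairs, (F3) gives
\[
\mu(g|_{V_0})\leq2N\nu(D)+\tfrac{\varepsilon}{2}\dim V_0 .
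\]
Put $n_1=4N\nu(D)/\varepsilon$.

If $\dim U\leq2$, then $\mu(g)\leq\varepsilon\dim V$ for large $\dim V$. We apply Lemma~\ref{lem:tower} to $V$ itself, replace $U$ by $0$, and put $W=0$ and $W'=R$. Then $\dim U'\geq\dim V/(h+1)\geq50$.

If $\dim U\geq3$ and $\dim V_0\geq n_1$, we apply Lemma~\ref{lem:tower} to $V_0$ and write $R=W\perp W'$ with $W$ a plane.

If $\dim V_0<n_1$, we let $W$ be the sum of $V_0$ and one batch, which we remove from the $U_i$, and put $U'=W'=0$. Then $3\leq\dim W\leq n_1+ND$, while $\dim U$ is large. In the last two cases (iii) and (iv) follow from (F2).
\end{proof}

\section{Ports for small cancellation words}\label{sec:ports}

From now on $w=y_1\cdots y_\ell$ satisfies $C'(1/100)$, and indices are read modulo $\ell$. We may assume that every generator occurs in $w$. If $\ell\leq100$, each generator occurs only once and $w$ is surjective on every group. So let $\ell>100$ and put $p=\lceil\ell/100\rceil<\ell/50$. A word of length $p$ is a prefix of at most one cyclic shift of $w^{\pm1}$.

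A \emph{graph} is a set of vertices on which each generator acts as a partial bijection. Thus $F$-sets are graphs. If $y$ is a generator or the inverse of one and $vy$ is defined, there is an edge $(v,y)$ from $v$ to $vy$, and $(vy,y^{-1})$ is the same edge run backwards. A \emph{step of index $i$} is a pair $(v,i)$ such that $vy_i$ is defined. It runs along the edge $(v,y_i)$, and its successor is $(vy_i,i+1)$ if this is a step. A \emph{trajectory} is a sequence of successive steps. In a finite $F$-set, the closed trajectories correspond to the cycles of $w$.

We describe graphs by \emph{diagrams}. A diagram consists of finitely many disjoint \emph{special edges}, each labelled by a generator, and finitely many \emph{strands}. A strand is a path spelling some $y_iy_{i+1}\cdots y_{i'}$, or a cycle spelling $w$. Some of its steps, including both extreme steps of a path, are glued to special edges with the matching letter. We require that the glued steps of a strand are at least $4p$ apart, and that no two steps of the same index are glued to the same special edge. The graph of the diagram is obtained by folding, that is, by repeatedly identifying edges with the same label and the same initial vertex \cite{Sta}.

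\begin{lemma}\label{lem:fold}
Folding affects only edges of strands fewer than $p$ steps away from a glued step, and identifies them only with edges near the same special edge. Every maximal trajectory in the resulting graph is one of the following:
\begin{enumerate}[(i)]
\item a closed strand;
\item an open strand, prolonged at each end by fewer than $p$ steps, none of them on a special edge;
\item a trajectory of fewer than $4p$ steps. At most one of these is on a special edge, and that step belongs to no strand.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the arms of strands leaving one end of a special edge $e$. Read outwards and starting with $e$, they spell prefixes of different cyclic shifts of $w^{\pm1}$. So any two of them share fewer than $p$ edges. Hence folding produces a tree around each special edge, and these trees are joined by unbranched segments of length greater than $2p$.

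A trajectory which runs along $p$ consecutive edges of a strand does so in the same direction and with the same indices as the strand. So a maximal trajectory containing no strand crosses no unbranched segment, and is of type (iii). Beyond the end of an open strand, a trajectory can only follow an arm belonging to a different cyclic shift, and thus stops after fewer than $p$ steps.
\end{proof}

Let $z$ be an element of some group. The \emph{$z$-track} is the following diagram. For each generator $x$ it has four special $x$-edges: two \emph{sources}, with \emph{tags} $z$ and $z^{-1}$, and two \emph{sinks}, with tags $z$ and $z^{-1}$. A step \emph{reads} the tag of its edge, inverted if the edge is run backwards. All other edges have tag $1$. For each index $i$ and each $\eta=\pm1$ there is an open strand $(i,\eta)$ with steps $i,\ldots,i+8p$. Its first step is glued to the source on which it reads $z^\eta$, and its last step to the sink on which it reads $z^{-\eta}$. Every step on a special edge then belongs to exactly one strand.

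Now let $z,u$ be free generators of a free group, put $c=z^{-1}u^{-1}zu$, and fix an index $j$. Take a $c$-track, a $z$-track and a $u$-track, and delete from them the strands $(j,1)$, $(j+12p,-1)$ and $(j+16p,-1)$, respectively. This releases six steps on special edges, whose indices and readings are as follows:
\[
\begin{array}{c|c|c|c|c|c}
j&j+8p&j+12p&j+16p&j+20p&j+24p\\ \hline
c&c^{-1}&z^{-1}&u^{-1}&z&u
\end{array}
\]
Add one open strand with steps $j+8p,\ldots,j+24p$, glued at the last five of them. The graph $\Delta_j$ of this diagram is the \emph{$j$-port}. The first of the six steps belongs to no strand. We denote it by $(o,j)$ and call it the \emph{free step}.

By Lemma~\ref{lem:fold}, $\Delta_j$ has no closed trajectory. Along each maximal trajectory the readings multiply to $1$, with one exception: on the trajectory through the free step, that step reads $c$ and all others read $1$.

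Let $\rho\colon F\to\Gamma$ be a homomorphism and $K$ a group. A \emph{$j$-port for $\rho$} is a family of homomorphisms $\iota_v\colon K\to\Gamma$, indexed by the vertices of $\Delta_j$, with the following properties. The images of different $\iota_v$ commute, all $\iota_v$ induce the same map to $\Gamma/\Gamma'$, and
\[
\rho(y)^{-1}\iota_v(k)\rho(y)=\iota_{vy}(k)\qquad\text{for all edges $(v,y)$ and all $k\in K$.}
\]

\begin{lemma}\label{lem:absorb}
Suppose that a $j$-port for $\rho$ is given for each $j$ in some set of indices, and that the images belonging to different ports commute. For these $j$, let $c_j$ be the image under $\iota_o$ of a commutator in the group of the $j$-port. For the other indices let $c_j=1$. Then there are $\Phi_x\in\Gamma'$ and $\Psi\in\Gamma$, all in the group generated by the images, such that the homomorphism $\rho'\colon x\mapsto\Phi_x\rho(x)$ satisfies
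\[
\Psi\rho'(w)\Psi^{-1}=c_1\rho(y_1)\,c_2\rho(y_2)\cdots c_\ell\rho(y_\ell).
\]
In particular, if $\rho(F)\leq\Gamma'$, then the right-hand side lies in $w(\Gamma')$.
\end{lemma}

\begin{proof}
In each port, specialize $z,u$ to elements of its group such that $c$ becomes the given commutator. All products below run over the vertices of all the ports.

Let $\varphi(v,y)$ be the reading of the edge $(v,y)$, and $1$ if there is no such edge. Put $\Phi_y=\prod_v\iota_v(\varphi(v,y))$. Tags occur in inverse pairs, so $\Phi_x\in\Gamma'$. Since $\varphi(vy,y^{-1})=\varphi(v,y)^{-1}$, the formula $\rho'(y)=\Phi_y\rho(y)$ also holds for inverses of generators.

Suppose that a step of index $i$ ends at $v$. Let $\psi_i(v)$ be the product of the readings along its maximal trajectory, up to and including this step, where the free step is ignored. If no such step exists, put $\psi_i(v)=1$. Then $\psi_{i-1}(v)=1$ whenever $vy_i$ is undefined, because the readings along a whole maximal trajectory multiply to $1$. For every step $(v,i)$ we have
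\[
\psi_{i-1}(v)\varphi(v,y_i)=\psi_i(vy_i),
\]
except for the free step, where the left side is $c$ and the right side is $1$. With $\Psi_i=\prod_v\iota_v(\psi_i(v))$ this gives $\Psi_{i-1}\rho'(y_i)=c_i\rho(y_i)\Psi_i$. The claim follows with $\Psi=\Psi_0=\Psi_\ell$.
\end{proof}

\section{Finite actions containing ports}\label{sec:act}

Put $a=\lfloor\ell/4\rfloor$, $r=\lfloor\ell/2\rfloor$ and $b=\lfloor3\ell/4\rfloor$. We define a graph $E$ by the following diagram.
\begin{itemize}
\item For each generator there is a special edge, its \emph{socket}.
\item For each index $i$ there is a closed strand $B_i$, whose step $i$ is glued to the socket of the corresponding generator.
\item For $a\leq i\leq b$ there is a separate copy of the diagram of $\Delta_1$, and step $1$ of $B_i$ is glued in as its free step.
\item For $b\leq i\leq\ell+a$ there is a separate copy of the diagram of $\Delta_r$, and step $r$ of $B_i$ is glued in as its free step.
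\end{itemize}
So every $B_i$ carries a port, and $B_a$ and $B_b$ carry two. The glued steps of $B_i$ are at least $\ell/4-2>4p$ apart. By Lemma~\ref{lem:fold}, the ports are vertex-disjoint subgraphs of $E$ which avoid the sockets. Every trajectory of $E$ with more than $\ell/2$ steps runs along some $B_i$, since the others have at most $18p+1$ steps. Every step on a socket belongs to some $B_i$.

Let $f_i$ be the edge of step $i+2p$ of $B_i$. It lies on no other strand. Following $B_i$ from its socket, one meets $f_i$ before any port.

Let $A$ be a cyclic group with a distinguished generator $1$. A \emph{weight function} on a graph assigns elements of $A$ to the edges, changing sign when an edge is run backwards. Let $\alpha_E$ give weight $1$ to each $f_i$, in the direction of $B_i$, and weight $0$ to all other edges of $E$.

We recall what we need about the group $G=F/\langle\!\langle w\rangle\!\rangle$. Call a word \emph{Dehn reduced} if it is reduced and has no subword which is more than half of a cyclic shift of $w^{\pm1}$.

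\begin{enumerate}[(G1)]
\item $G$ is hyperbolic, and a non-empty Dehn reduced word is non-trivial in $G$ \cite[Chapter~V]{LyS}. In the Cayley graph, a path with Dehn reduced label and a geodesic with the same endpoints are at Hausdorff distance at most $\ell$, since a reduced diagram between them is a ladder \cite{MW}.
\item $G$ acts properly and cocompactly on a CAT(0) cube complex \cite{Wis}, and so is virtually compact special \cite{Ago}. Hence, by \cite{HW}, its quasiconvex subgroups are closed in the profinite topology. Moreover, $G$ has a subgroup $G_0$ of finite index such that every quasiconvex subgroup of $G_0$ is a retract of a subgroup of finite index in $G_0$.
\end{enumerate}

\begin{lemma}\label{lem:Y}
Let $A=\ZZ/k$ with $k\geq2$, or let $w\notin[F,F]$ and $A=\ZZ$. Then $E$ embeds in a finite $F$-set $Y$ on which $w$ acts trivially, in such a way that $\alpha_E$ extends to a weight function $\alpha$ on $Y$ with sum $1$ along every closed trajectory.
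\end{lemma}

\begin{proof}
Let $\widetilde G$ be the quotient of $F$ obtained by making $w$ central and, if $A=\ZZ/k$, imposing $w^k=1$. The kernel of $\widetilde G\to G$ is $\langle w\rangle$, and it is isomorphic to $A$. Indeed, if $A=\ZZ$, there is a homomorphism $\chi\colon\widetilde G\to\QQ$ with $\chi(w)=1$. If $A=\ZZ/k$, use the Magnus embedding $x_i\mapsto1+X_i$. Truncate after the lowest non-zero homogeneous part of $w-1$, and reduce modulo $k$ times the greatest common divisor of its coefficients. This gives a finite quotient of $\widetilde G$ in which $w$ has order $k$. In particular, in this case $\widetilde G$ has a subgroup of finite index which embeds in $G$.

We may treat each component of $E$ separately, so assume that $E$ is connected, and fix a base vertex. For a path $\gamma$ in $E$, let $\lambda(\gamma)\in\widetilde G$ be its label times $w^{-\alpha_E(\gamma)}$. If the label of a reduced path $\gamma$ is not Dehn reduced, then $\gamma$ runs along more than half of some $B_i$. Replacing this part by the complementary arc of $B_i$ shortens $\gamma$, and changes neither its endpoints nor $\lambda(\gamma)$. So every path can be made Dehn reduced in this way.

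Let $\widetilde J\leq\widetilde G$ consist of the elements $\lambda(\gamma)$ for loops $\gamma$ at the base vertex, and let $J$ be its image in $G$. By (G1), $J$ is quasiconvex. Also by (G1), a path whose label is trivial in $G$ is closed and has $\lambda(\gamma)=1$. Thus $\widetilde J\to J$ is an isomorphism. Choose a path $\gamma_v$ from the base vertex to each vertex $v$. Then the finite set $\Sigma\subseteq G$ of images of the elements $\lambda(\gamma_v)\lambda(\gamma_{v'})^{-1}$, $v\neq v'$, is disjoint from $J$.

We claim that there is a subgroup $\widetilde S\geq\widetilde J$ of $\widetilde G$ which meets $\langle w\rangle$ trivially, and whose image $S\leq G$ has finite index and misses $\Sigma$. If $A=\ZZ/k$, then (G2), applied to a subgroup of finite index in $J$, shows that $\widetilde J$ is closed in the profinite topology of $\widetilde G$. So some overgroup of finite index misses the finite set consisting of $w,\ldots,w^{k-1}$ and the preimage of $\Sigma$.

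Let $A=\ZZ$. Then $\chi$ induces a homomorphism $\chi_J\colon J\cong\widetilde J\to\QQ$. By (G2), $J_0=J\cap G_0$ is a retract of some $G_1\leq G_0$ of finite index, and there is a normal subgroup $L\leq G_1$ of finite index in $G$ such that $JL$ misses $\Sigma$. The retraction extends $\chi_J|_{J_0}$ to $J_0L$. Now $J\cap J_0L=J_0$, and $J$ is transitive on the cosets of $J_0L$ in $JL$. Hence the transfer of this extension to $JL$, divided by $[J:J_0]$, is a homomorphism $\chi'\colon JL\to\QQ$ extending $\chi_J$. On the preimage of $JL$ in $\widetilde G$, the homomorphism $\chi-\chi'$ vanishes on $\widetilde J$, sends $w$ to $1$, and has cyclic image. Its kernel $\widetilde S$ proves the claim.

Put $Y=S\backslash G$. The map $\widetilde S\backslash\widetilde G\to Y$ is $F$-equivariant, and $\langle w\rangle\cong A$ acts simply transitively on its fibres. The assignment $\sigma(v)=\widetilde S\lambda(\gamma_v)$ induces an embedding of $E$ in $Y$, and satisfies $\sigma(v)y=\sigma(vy)w^{\alpha_E(v,y)}$ for each edge of $E$. Extend $\sigma$ to a section over $Y$, and define $\alpha$ by the same formula.
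\end{proof}

The set $Y$ will account for the repeated part in Lemma~\ref{lem:dec}. For the tower we need actions in which $w$ has long cycles, and every cycle passes through a port. A \emph{marked} $F$-set is a finite $F$-set on which $F$ acts by even permutations, together with a family of vertex-disjoint copies of $\Delta_1$. The copies of the vertex $o$ are its \emph{marks}, and we require that every cycle of $w$ contains a mark.

\begin{lemma}\label{lem:long}
There are an integer $M\geq2$ and marked $F$-sets $\Omega_0,\Omega_1$ of sizes $M$ and $M+1$, such that $\Omega_0$ has a mark $s$ for which $sw$ is also a mark.
\end{lemma}

\begin{proof}
Take $Y$ from Lemma~\ref{lem:Y} for $A=\ZZ/2$. After doubling $Y$, we may assume that $F$ acts by even permutations. For each of the $|Y|$ closed trajectories, count with signs how often it runs along each edge outside the ports. This vector is non-zero, since $\alpha$ vanishes on the ports. Hence, for every large prime $m$, there is a weight function $\beta$ with values in $\ZZ/m$ which vanishes on the ports and has non-zero sum along each closed trajectory.

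Let $F$ act on $Y\times\ZZ/m$ by $(v,t)y=(vy,t+\beta(v,y))$. This action is again even and has $|Y|$ closed trajectories. Each port lifts to $m$ disjoint copies. Put $M=m|Y|$, and let $\Omega$ be $Y\times\ZZ/m$, with or without one additional point fixed by $F$.

Choose at most $|Y|+1$ edges of $\Omega$, none in a port, such that every closed trajectory runs along one of them. For each chosen edge pick two lifts of the socket with the same generator. As $m$ is large, we may take these lifts at distance more than $2\ell$ from each other and from all chosen edges. For each of the resulting triples of edges, permute the three terminal vertices cyclically. The new action is even and contains the same ports.

Every closed trajectory of the new action runs along a modified edge, and at least one end of such an edge comes from a lift of a socket. On that side, the trajectory follows a lift of some $B_i$ for $\ell-1$ steps. So it contains the free step of a $1$-port or of an $r$-port.

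Now cut the closed trajectories just before each free step of an $r$-port. Since $m$ is large, at least three of the resulting arcs are undisturbed lifts of $B_a$. These have length $\ell$ and contain the free step of a $1$-port. Glue all the arcs into a single closed trajectory in which the first two of these lifts are consecutive. Alternatively, do the same, but close the third lift up on itself. The two gluings are permutations of the set of $r$-ports which differ by a transposition. So one of them, say $\tau$, is even, and hence is a commutator in the symmetric group of this set.

Letting this symmetric group permute the copies of each vertex of $\Delta_r$ gives an $r$-port for the action. Apply Lemma~\ref{lem:absorb} to $\tau$. The permutations $\Phi_x$ and $\Psi$ fix all vertices of the $1$-ports. So the new action is even and contains the same $1$-ports. By the choice of $\tau$, each cycle of $w$ contains a mark, and two marks are consecutive.
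\end{proof}

\section{Surjectivity on alternating and classical groups}\label{sec:proof}

We can now prove all parts of the main result at once.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $M$ from Lemma~\ref{lem:long}, put $h=M^2-1$, and take $D$ from Lemma~\ref{lem:dec}. These numbers depend only on $w$. In case (ii) let $A=\ZZ$. In cases (i) and (iii) let $A=\ZZ/k$, where $k\geq2$ is a multiple of the orders of all isometries of spaces of dimension at most $D$. Only in case (iii) does this depend on $q$. Take $Y$ and $\alpha$ from Lemma~\ref{lem:Y}, and put $N=|Y|$.

Let $\dim V$ be large in terms of $h$ and $N$, let $H=\GI(V)'$, and let $g\in H$. Decompose $V$ as in Lemma~\ref{lem:dec}, and write
\[
V_1=U_1\perp\cdots\perp U_N\perp W,\qquad V_2=U'\perp\cdots\perp U'g^{h-1}\perp W'.
\]
We construct a homomorphism $\rho\colon F\to H$ preserving $V_1$ and $V_2$, and then correct it by Lemma~\ref{lem:absorb}.

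\smallskip
\emph{Step 1: the tower.} Identify $W'$ with a summand of $U'$ and write $U'=W'\perp U''$. Then $V_2$ consists of a tower with base $U''$ and $h=(M-1)(M+1)$ levels, a tower with base $W'$ and $h$ levels, and one more copy of $W'$. The levels of a tower are identified with each other by powers of $g$.

Cut the cycles of $w$ on $\Omega_0$ and $\Omega_1$ into segments $s,sw,sw^2,\ldots$, each running from a mark up to just before the next mark. List the segments of $M-1$ copies of $\Omega_1$ one after the other, and match the listed points with the levels of the first tower. Similarly, list the segments of $M$ copies of $\Omega_0$, ending with a segment of length one. Match these $h+1$ points with the levels of the second tower, followed by the extra copy of $W'$.

Let $\rho$ act on $V_2$ by permuting these summands as $F$ permutes the points. The permutations are even, so this action is by elements of $\GI(V_2)'$. Call a summand \emph{marked} if its point is a mark. Each unmarked summand is a level other than a base. The maps $\rho(w)$ and $g$ agree on the preceding level, and both map the complement of that level to the complement of the unmarked one.

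\smallskip
\emph{Step 2: the repeated part.} If $U=0$, then $V_1=0$; we put $\tau=\tau'=1$, $\Pi=\rho(w)$, $Z=0$ and go to Step~3. Otherwise write $U=W\perp U_0$. Consider the space
\[
\widehat V_1=\Bigl(\mathop{\perp}_{v\in Y}U_v\Bigr)\perp W_*,
\]
where the $U_v$ are copies of $U$ and $W_*$ is a copy of $W$. For the moment we work in $\widehat V_1\perp V_2$, which is isometric to $V$, and write $H$ for the derived subgroup of its isometry group.

For a generator $x$, let $\rho(x)$ map $U_v$ to $U_{vx}$ by $T^{\alpha(v,x)}$, which is well defined by the choice of $A$. We make one exception, at the socket $(v,x)$, whose weight is zero. There $\rho(x)$ maps the $U_0$-part of $U_v$ to that of $U_{vx}$ and the $W$-part of $U_v$ to $W_*$, both by the identity. It maps $W_*$ to the $W$-part of $U_{vx}$ by some $\theta_x\in\GI(W)$. By (F1) we can choose $\theta_x$ such that $\rho(x)\in H$.

Write $W(i,t)$ for the $W$-part of $U_v$, where $v$ is the vertex of $B_i$ at which step $t$ begins. The effect of $W_*$ is that $\rho(y_{i-1}y_i)$ maps $W(i-1,i-1)$ through $W_*$ to $W(i,i+1)$, by some $\kappa_i\in\GI(W)$. In other words, the $W$-part leaves $B_{i-1}$ at its socket and continues on $B_i$. We undo this at the ports, by two isometries $\tau$ and $\tau'$:
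\begin{itemize}
\item $\tau$ maps $W(i,1)$ to $W(i-1,1)$ by $\kappa_i^{-1}$ for $a<i\leq b$, and $W(a,1)$ to $W(b,1)$ by the identity;
\item $\tau'$ maps $W(i,r)$ to $W(i-1,r)$ by $\kappa_i^{-1}$ for $b<i\leq\ell+a$, and $W(b,r)$ to $W(a,r)$ by some element of $\GI(W)$.
\end{itemize}
Both are the identity on all other summands. By (F1) we can choose the last element of $\GI(W)$ such that $\tau'\in H$. Put
\[
\Pi=\tau\,\rho(y_1\cdots y_{r-1})\,\tau'\,\rho(y_r\cdots y_\ell).
\]
Clearly $\Pi=\rho(w)$ on $V_2$. To determine $\Pi$ on $\widehat V_1$, we follow summands once around this cyclic product.

A closed trajectory of $Y$ other than the $B_i$ contains neither a step on a socket nor the free step of a port. Its total weight is $1$. So if it starts at $v$, then $U_v$ is invariant and $\Pi$ acts on it as $T$.

Next, start with the copy of $U$ at the beginning of the edge $f_i$ of $B_i$. Along $f_i$ the map $T$ is applied. After that, the $U_0$-part stays on $B_i$ and returns to its starting point by the identity. The $W$-part follows $B_i$ to the next port. This is the $1$-port if $a<i\leq b$, and the $r$-port if $b<i\leq\ell+a$. There it is moved to $B_{i-1}$ by $\kappa_i^{-1}$. It follows $B_{i-1}$ to the socket, meeting neither $f_{i-1}$ nor another port. It then passes through $W_*$ back to $B_i$, picking up $\kappa_i$, and returns to its starting point. So each $B_i$ also gives an invariant summand for $\Pi$ which is isometric to $(U,T)$.

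Finally, $Z=W(a,1)$ is moved by $\tau$ to $B_b$, follows $B_b$ to step $r$, is moved by $\tau'$ to $B_a$, and follows $B_a$ back to $Z$.

At each stage, these routes occupy different summands, and together they fill the space. Hence $\widehat V_1$ is the sum of $Z\cong W$ and $N$ further summands. All of them are $\Pi$-invariant, and $\Pi$ acts on each of the last $N$ as $T$ up to isometry. We now identify $\widehat V_1$ with $V_1$, so that $Z$ corresponds to $W$, these $N$ summands correspond to the $U_i$, and $\Pi=g$ on each $U_i$.

\smallskip
\emph{Step 3: the correction.} Let $V_S$ be the sum of the marked summands of $V_2$ and of the $W(i,1)$ for $a\leq i\leq b$. By Steps 1 and 2, $c=\Pi^{-1}g$ is the identity on each $U_i$ and on each unmarked summand of $V_2$, and preserves their complements. So $c$ is supported on $Z$ and the marked summands. In particular, $c\tau\in\GI(V_S)$. The element
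\[
c\Pi=(c\tau)\,\rho(y_1\cdots y_{r-1})\,\tau'\,\rho(y_r\cdots y_\ell)
\]
is conjugate to $g$ in $\GI(V)$. Since $g$, $\tau'$ and $\rho(F)$ lie in $H$, so does $c\tau$.

Each of the summands making up $V_S$ sits at the vertex $o$ of its own copy of $\Delta_1$. For a vertex $v$ of $\Delta_1$, the corresponding summands at the copies of $v$ form a copy of $V_S$. These copies are distinct summands of $V$. Along the edges of $\Delta_1$, the action $\rho$ identifies them by the identity, since ports have weight zero and contain no socket. So they define a $1$-port for $\rho$ with group $\GI(V_S)$. In the same way, if $U\neq0$, the sum $V_S'$ of the $W(i,r)$ for $b\leq i\leq\ell+a$ gives an $r$-port with group $\GI(V_S')$, and this group contains $\tau'$. The two ports are supported on different summands, so they commute.

By Lemma~\ref{lem:dec}(iv) and $\ell>100$, we have $\dim V_S\geq50$, and also $\dim V_S'\geq50$ if $U\neq0$. So $c\tau$ and $\tau'$ are commutators in the groups of their ports, by (F1). Lemma~\ref{lem:absorb} now gives $c\Pi\in w(H)$. Since $w(H)$ is invariant under conjugation by $\GI(V)$, we conclude that $g\in w(H)$.
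\end{proof}

We close with two remarks on the scope of the argument.

\begin{remark}
If $\phi$ is a homomorphism from $F$ to a free group, every value of $\phi(w)$ is a value of $w$. So the conclusions of Theorem~\ref{thm:main} pass to every word which has a homomorphic image satisfying the corresponding hypotheses.
\end{remark}

\begin{remark}
The field enters the bound in Theorem~\ref{thm:main}(iii) only through the choice of $A$. For $w\in[F,F]$, Lemma~\ref{lem:Y} is false with $A=\ZZ$, since the weights of all closed trajectories then add up to zero. That lemma also needs the one-relator group $G$ to have many finite quotients. There are non-cyclic torsion-free one-relator groups all of whose finite quotients are cyclic \cite{Bau}, so an extension to all non-power words would require a different source of finite actions.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Ago} I. Agol, \emph{The virtual Haken conjecture} (with an appendix by I. Agol, D. Groves and J. Manning), Doc. Math. 18 (2013), 1045--1087.

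\bibitem{AO} G. N. Arzhantseva and A. Yu. Ol'shanskii, \emph{The class of groups all of whose subgroups with lesser number of generators are free is generic}, Math. Notes 59 (1996), 350--355.

\bibitem{BGG} T. Bandman, S. Garion and F. Grunewald, \emph{On the surjectivity of Engel words on $\PSL(2,q)$}, Groups Geom. Dyn. 6 (2012), 409--439.

\bibitem{Bau} G. Baumslag, \emph{A non-cyclic one-relator group all of whose finite quotients are cyclic}, J. Austral. Math. Soc. 10 (1969), 497--498.

\bibitem{Con} M. D. E. Conder, \emph{Generators for alternating and symmetric groups}, J. London Math. Soc. (2) 22 (1980), 75--86.

\bibitem{DM} R. Dougherty and J. Mycielski, \emph{Representations of infinite permutations by words (II)}, Proc. Amer. Math. Soc. 127 (1999), 2233--2243.

\bibitem{ET} A. Elkasapy and A. Thom, \emph{About Got\^o's method showing surjectivity of word maps}, Indiana Univ. Math. J. 63 (2014), 1553--1565.

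\bibitem{GLOST} R. M. Guralnick, M. W. Liebeck, E. A. O'Brien, A. Shalev and P. H. Tiep, \emph{Surjective word maps and Burnside's $p^aq^b$ theorem}, Invent. Math. 213 (2018), 589--695.

\bibitem{HW} F. Haglund and D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008), 1551--1620.

\bibitem{JLO} S. Jambor, M. W. Liebeck and E. A. O'Brien, \emph{Some word maps that are non-surjective on infinitely many finite simple groups}, Bull. Lond. Math. Soc. 45 (2013), 907--910.

\bibitem{Lar} M. Larsen, \emph{Word maps have large image}, Israel J. Math. 139 (2004), 149--156.

\bibitem{LS} M. Larsen and A. Shalev, \emph{Word maps and Waring type problems}, J. Amer. Math. Soc. 22 (2009), 437--466.

\bibitem{LST} M. Larsen, A. Shalev and P. H. Tiep, \emph{The Waring problem for finite simple groups}, Ann. of Math. (2) 174 (2011), 1885--1950.

\bibitem{Lie} M. W. Liebeck, \emph{Width questions for finite simple groups}, in: Groups St Andrews 2013, Cambridge Univ. Press, 2015.

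\bibitem{LOST1} M. W. Liebeck, E. A. O'Brien, A. Shalev and P. H. Tiep, \emph{The Ore conjecture}, J. Eur. Math. Soc. 12 (2010), 939--1008.

\bibitem{LOST2} M. W. Liebeck, E. A. O'Brien, A. Shalev and P. H. Tiep, \emph{Commutators in finite quasisimple groups}, Bull. Lond. Math. Soc. 43 (2011), 1079--1092.

\bibitem{LyS} R. C. Lyndon and P. E. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem{MW} J. P. McCammond and D. T. Wise, \emph{Fans and ladders in small cancellation theory}, Proc. London Math. Soc. (3) 84 (2002), 599--644.

\bibitem{Ore} O. Ore, \emph{Some remarks on commutators}, Proc. Amer. Math. Soc. 2 (1951), 307--314.

\bibitem{ST1} J. Schneider and A. Thom, \emph{A note on the normal subgroup lattice of ultraproducts of finite quasisimple groups}, arXiv:1709.06286.

\bibitem{ST2} J. Schneider and A. Thom, \emph{Word images in symmetric and classical groups of Lie type are dense}, arXiv:1802.09289.

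\bibitem{Sha} R. Sharp, \emph{Local limit theorems for free groups}, Math. Ann. 321 (2001), 889--904.

\bibitem{Sta} J. R. Stallings, \emph{Topology of finite graphs}, Invent. Math. 71 (1983), 551--565.

\bibitem{Wal} G. E. Wall, \emph{On the conjugacy classes in the unitary, symplectic and orthogonal groups}, J. Austral. Math. Soc. 3 (1963), 1--62.

\bibitem{Wil} R. A. Wilson, \emph{The finite simple groups}, Springer, 2009.

\bibitem{Wis} D. T. Wise, \emph{Cubulating small cancellation groups}, Geom. Funct. Anal. 14 (2004), 150--214.

\end{thebibliography}

\end{document}
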